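# Degree-robust stability and Fortin operators for Taylor–Hood elements in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Taylor–Hood pair $P_k$–$P_{k-1}$ is inf–sup stable uniformly in both the mesh size $h$ and the degree $k\ge2$. This holds in every dimension, on shape-regular simplicial meshes in which every element has an interior vertex. We construct a local, $L^2$-bounded Fortin operator whose $H^1$ bound is independent of $k$ and whose $L^2$ error is $O(h/k)$. It follows that the Darcy–Stokes inf–sup condition of Mardal, Schöberl and Winther holds uniformly in $\varepsilon$, $h$ and $k$ when $\varepsilon\ge h/k$. The order $1/k$ of this threshold is sharp. The main tool is a degree-robust polynomial right inverse of the divergence with zero boundary values on a $d$-simplex.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected polytope whose boundary is locally a Lipschitz graph. Let $\mathcal T$ be a conforming simplicial mesh with element diameters $h_T$, and put $h=\max h_T$. The hat function of a vertex $z$ is $\lambda_z$, and its support is the star $\omega_z$. We make the standard assumption

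**(A)** every element has a vertex in the interior of $\Omega$.

For $k\ge2$, let $V\subset H^1_0(\Omega)^d$ be the continuous piecewise $P_k$ vector fields, and let $Q$ be the continuous piecewise $P_{k-1}$ functions. We write $\|\cdot\|$ for the $L^2$ norm and $\|\cdot\|_s$ for the $H^s$ norm. Constants in $\lesssim$ depend only on $d$, $\Omega$ and shape regularity. They never depend on $h$, $k$ or $\varepsilon$. Quasi-uniformity is not assumed.

For the problem $(I-\varepsilon^2\Delta)u-\nabla p=f$, $\operatorname{div}u=g$, with $0<\varepsilon\le1$, the natural norms are
$$
\|v\|_{V,\varepsilon}^2=\|v\|^2+\varepsilon^2\|\nabla v\|^2,\qquad
\|q\|_{Q,\varepsilon}^2=\inf_{r\in H^1(\Omega)}\big(\|\nabla r\|^2+\varepsilon^{-2}\|q-r\|^2\big),
$$
where pressures are taken modulo constants. Mardal, Schöberl and Winther [MSW, Theorem 3.1] proved
$$
\|q\|_{Q,\varepsilon}\lesssim\sup_{v\in H_0^1(\Omega)^d}\frac{(\operatorname{div}v,q)}{\|v\|_{V,\varepsilon}},\qquad q\in L^2(\Omega).\tag{1.1}
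$$
We study the discrete constant
$$
\beta_k(\varepsilon)=\inf_{q\in Q/\mathbb R}\ \sup_{v\in V}\frac{(\operatorname{div}v,q)}{\|v\|_{V,\varepsilon}\|q\|_{Q,\varepsilon}}.
$$
Up to equivalence of norms, $\beta_k(1)$ is the usual Stokes inf–sup constant.

### Previous results

*Fixed degree.* In [MSW], a Fortin operator bounded in both $L^2$ and $H^1$ is constructed for $d=k=2$ on quasi-uniform meshes. Guzmán, Salgado and Sayas [GSS] obtained the $\varepsilon$-uniform inf–sup condition for each fixed $k$ on quasi-uniform meshes with $d=2,3$. Diening, Storn and Tscherpel [DST] constructed a local Fortin projection, bounded in $L^p$ and $W^{1,p}$, for $k=2$ and all $d$ under (A). Local Fortin operators for $k\ge d$ are due to Girault and Scott [GS], and trace-preserving ones to Eickmann and Tscherpel [ET]. Stokes stability in three dimensions under (A) goes back to Boffi [B]. None of these results controls the dependence on $k$.

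*Uniformity in the degree.* For $d=2$ and $k\ge4$, Ainsworth and Parker [AP1, AP2] proved $k$-uniform stability of divergence-free elements. Their Scott–Vogelius bound implies a Taylor–Hood bound on meshes without singular vertices, but the constant degenerates as a vertex becomes singular. Parker and Süli [PS] gave $L^p$ versions and degree-explicit Fortin operators. Lederer and Schöberl [LS] treated $H(\operatorname{div})$-conforming elements. All of this work is two-dimensional. To my knowledge, $k$-uniform stability of the Taylor–Hood pair on tetrahedra has not been proved before, even for $\varepsilon=1$.

### New results

Let $U_T$ be the union of $T$ and three layers of neighbouring elements.

**Theorem 1.** Assume (A). For every $d\ge2$ and $k\ge2$ there is a linear map $\Pi:L^2(\Omega)^d\to V$ such that, for all $q\in Q$ and $T\in\mathcal T$,
$$
(\Pi v,\nabla q)=(v,\nabla q),\qquad \|\Pi v\|_{L^2(T)}\lesssim k\,\|v\|_{L^2(U_T)}.
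$$
For $v\in H_0^1(\Omega)^d$ it also satisfies
$$
\|\nabla(v-\Pi v)\|_{L^2(T)}+\frac{k}{h_T}\|v-\Pi v\|_{L^2(T)}\lesssim\|\nabla v\|_{L^2(U_T)}.
$$

**Theorem 2.** Assume (A). Then
$$
\beta_k(\varepsilon)\gtrsim\frac1{\min\{k,\ 1+h/(k\varepsilon)\}}.
$$
In particular, the Stokes inf–sup constant is bounded below independently of $h$ and $k$. For $\varepsilon\ge h/k$, the block preconditioner
$$
\operatorname{diag}\big((I-\varepsilon^2\Delta_h)^{-1},\ (-\Delta_h)^{-1}+\varepsilon^2I\big)
$$
of [MSW] gives condition numbers bounded independently of $\varepsilon$, $h$ and $k$.

Both theorems rest on the following result.

**Theorem 3.** Let $T$ be a shape-regular $d$-simplex. Suppose $q\in P_{k-1}(T)$ has mean zero and vanishes on all $(d-2)$-dimensional faces. Then $q=\operatorname{div}v$ for some $v\in P_k(T)^d\cap H_0^1(T)^d$ with $\|\nabla v\|\lesssim\|q\|$.

The conditions on $q$ are necessary. The case $d=2$ is due to [AP1]. For solvability when $d=3$, without a bound in $k$, see [N].

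Finally, some dependence on $k$ is unavoidable.

**Theorem 4.** Fix a mesh with an interior vertex, not necessarily satisfying (A). The constants below may depend on this mesh.

(a) Every linear $\Pi:L^2(\Omega)^d\to V$ with $(\Pi v-v,\nabla q)=0$ for all $v$ and all $q\in Q$ has $L^2$ operator norm at least $c\sqrt k$.

(b) If $k\varepsilon_k\to0$, then $\beta_k(\varepsilon_k)\to0$.

(c) If some vertex belongs to only one element, then $\beta_k(1)\le Ck^{-1/2}$.

**Scope.** We do not close the gap between $\sqrt k$ and $k$ for the $L^2$ norm of $\Pi$, and we do not claim that $\Pi$ is a projection. Assumption (A) is that of [B, DST]. For $d=2$ it is stronger than the boundary assumption in [MSW]. Part (c) shows that the corner triangles admitted there must be excluded from any degree-robust theorem.

**Sources of the method.** Section 2 adapts averaging and inclusion–exclusion constructions from polynomial extension theory [DGS] and the bubble transform [FW], together with Muñoz-Sola's device of dividing by barycentric coordinates [M]. Correcting traces by stream functions follows the two-dimensional work [AP1, LS]. Treating the skeleton before the element interiors is the classical Scott–Vogelius strategy. The additional ingredients are a splitting that does not raise the degree (Lemma 2.2), a spectral-gap argument for normal traces (Lemma 3.1), and an iteration that gains the factor $1/k$ (Lemma 5.2).

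## 2. Averaging and splitting on a simplex

In Sections 2 and 3, $T$ is a fixed reference simplex. Its vertices are $e_i$, its barycentric coordinates are $\lambda_i$, and its facets are $F_i=\{\lambda_i=0\}$, for $i\in N=\{0,\dots,d\}$.

For a multi-index $\alpha$, set $P_n^\alpha=\lambda^\alpha P_{n-|\alpha|}$, which is $\{0\}$ if $n<|\alpha|$. The indicator multi-index of a set $I$ is $1_I$, and $1_j=1_{\{j\}}$. Constants may depend on $\alpha$, but only $|\alpha|\le d+2$ will occur.

Fix $\theta=\phi^2$ with $\phi\in C_c^\infty(\operatorname{int}T)$ and $\int\theta=1$. Choose $\kappa>0$ such that all $\lambda_i\ge\kappa$ on $\operatorname{supp}\theta$. For $J\subset N$ and $a\in T$, define
$$
\rho_J=\sum_{j\in J}\lambda_j,\qquad M_J^ax=x+\sum_{j\in J}\lambda_j(x)(a-e_j).
$$
Thus $M_J^a:T\to T$ is the affine map that moves the vertices in $J$ to $a$ and fixes the others. Set
$$
E_Jp(x)=\int\theta(a)\,p(M_J^ax)\,da,\qquad E_J^\alpha(\lambda^\alpha p)=\lambda^\alpha E_Jp .
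$$
The following facts are immediate for a polynomial $p$.

- $E_Jp$ is a polynomial of no higher degree in the variables $(\lambda_i)_{i\notin J}$, and $E_\emptyset p=p$.
- $E_Jp=p$ on the face $T\cap\{\rho_J=0\}$.
- $E_Jp-E_{J\cup\{j\}}p$ vanishes on $F_j$, so it is divisible by $\lambda_j$.

We also use Hardy's inequality, applied along segments parallel to an edge at $e_i$:
$$
\|u/\lambda_i\|\lesssim\|\nabla u\|\quad\text{if }u=0\text{ on }F_i.\tag{2.1}
$$

**Lemma 2.1.** Let $J\ne\emptyset$, $\rho=\rho_J$, $E=E_J^\alpha$ and $u\in P_n^\alpha$. Uniformly in $n$,
$$
\|Eu\|+\|\rho\nabla Eu\|\lesssim\|u\|,\qquad
\|Eu/\rho\|\lesssim\|u/\rho\|,\qquad
\|\nabla Eu\|+\|\rho\nabla^2Eu\|\lesssim\|\nabla u\|.
$$

*Proof.* Call a smooth function $w(x,a)$, $x\in\operatorname{int}T$, *admissible* if it vanishes for $a\notin\operatorname{supp}\theta$ and satisfies $|\partial_x^\beta\partial_a^\gamma w|\le C_{\beta\gamma}\,\rho(x)^{-|\beta|}$ for all $\beta,\gamma$. Put
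$$
A_wu(x)=\int w(x,a)\,u(M_J^ax)\,da.
$$

Substitute $y=M_J^ax$, so that $dy=\rho(x)^d\,da$. On the support of $w$ we have $\kappa\rho(x)\le\rho(y)\le\rho(x)$ and $|x-y|\lesssim\rho(x)$. The kernel of $A_w$ is therefore bounded by $C\rho(x)^{-d}\mathbf 1_{|x-y|\le C\rho(x)}$, and also by the same expression with $\rho(y)$ in place of $\rho(x)$. Schur's test gives
$$
\|A_wu\|\lesssim\|u\|,\qquad\|A_wu/\rho\|\lesssim\|u/\rho\|.\tag{2.2}
$$

The vector $m_l(a)=\partial_{x_l}M_J^ax$ is affine in $a$ and independent of $x$. Moreover,
$$
\rho\,\partial_{x_l}[u(M_J^ax)]=m_l\cdot\nabla_a[u(M_J^ax)].
$$
Integration by parts in $a$ gives
$$
\rho\,\partial_lA_wu=A_{w'}u,\qquad w'=\rho\,\partial_{x_l}w-\operatorname{div}_a(wm_l),\tag{2.3}
$$
and $w'$ is again admissible.

Now $E=A_w$ with $w=\theta\prod_i r_i^{\alpha_i}$, where
$$
r_i=\lambda_i(x)/\mu_i,\qquad \mu_i=\lambda_i(M_J^ax)=\mathbf 1_{i\notin J}\,\lambda_i(x)+\rho(x)\lambda_i(a).
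$$
On $\operatorname{supp}\theta$ we have $\mu_i\ge\kappa\max\{\lambda_i(x),\rho(x)\}$. Hence each derivative $\partial_x^\beta\partial_a^\gamma$ of $\mu_i$ or of $\lambda_i(x)$ is $O(\mu_i\rho^{-|\beta|})$. By the quotient rule, $w$ is admissible. The first two estimates follow from (2.2) and (2.3).

Finally, $\partial_{x_l}r_i=(\partial_l\lambda_i-r_i\,\partial_{x_l}\mu_i)/\mu_i$. So $\partial_lEu$ is a finite sum of terms $A_{\tilde w}(\partial_mu)$ and $A_{\tilde w}(u/\lambda_i)$, with $\tilde w$ admissible and $\alpha_i>0$. The last estimate follows from (2.1)–(2.3). ∎

The next lemma replaces the splitting $u=\sum_j\lambda_ju$, which raises the degree.

**Lemma 2.2.** Let $J\ne\emptyset$ and $u=\lambda^\alpha p\in P_n^\alpha$. If $J\neq N$, assume that $p=0$ on $T\cap\{\rho_J=0\}$. If $J=N$, assume that $n>|\alpha|$. Then $u=\sum_{j\in J}u_j$ with $u_j\in P_n^{\alpha+1_j}$ and
$$
\|u_j\|\lesssim\|u\|,\qquad\|u_j\|_1\lesssim\|u\|_1+\|u/\rho_J\|.
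$$

*Proof.* Write $J=\{j_1,\dots,j_r\}$ and $J_s=\{j_1,\dots,j_s\}$, with $J_0=\emptyset$. Set
$$
u_{j_s}=\big(E^\alpha_{J_{s-1}}u-E^\alpha_{J_s}u\big)+\frac{\lambda_{j_s}}{\rho_J}E_J^\alpha u .
$$
These functions sum to $u$, and the bracket lies in $P_n^{\alpha+1_{j_s}}$.

If $J\ne N$, then $E_Jp$ is a polynomial in the independent variables $(\lambda_i)_{i\notin J}$ that vanishes when their sum is $1$. It is therefore divisible by $\rho_J$. If $J=N$, then $\rho_J=1$ and $E_Jp$ is constant. In both cases the last term lies in $P_n^{\alpha+1_{j_s}}$.

The bounds follow from Lemma 2.1, since $0\le\lambda_j/\rho_J\le1$ and $|\nabla(\lambda_j/\rho_J)|\lesssim1/\rho_J$ for $j\in J$. ∎

## 3. Proof of Theorem 3

By the Piola transformation it suffices to treat the reference simplex. We use the regularized Poincaré operator $R$ of Costabel and McIntosh [CM]. It is bounded from $L^2(T)$ to $H^1(T)^d$, maps $P_{k-1}$ into $P_k^d$ for every $k$, and satisfies $\operatorname{div}Rq=q$.

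### 3.1 The normal trace

**Lemma 3.1.** Every $q\in P_{k-1}$ with mean zero equals $\operatorname{div}v$ for some $v\in P_k^d$ with $v\cdot n=0$ on $\partial T$ and $\|v\|_1\lesssim\|q\|$.

*Proof.* For an affine map $M$, possibly singular, let $M^*v=\operatorname{adj}(DM)\,(v\circ M)$. Then
$$
\operatorname{div}M^*v=\det(DM)\,(\operatorname{div}v)\circ M
$$
and
$$
\det(M^*v,\tau_1,\dots,\tau_{d-1})=\det(v\circ M,DM\tau_1,\dots,DM\tau_{d-1}).
$$
By the second identity, the normal component of $M^*v$ on a facet depends only on $v$ and the restriction of $M$ to that facet. Define
$$
Bv=\sum_{J\subset N}(-1)^{|J|}\int\theta(a)\,(M_J^a)^*v\,da .
$$
This operator preserves $P_k^d$. It is bounded in $H^1$, by (2.2) applied to $v$ and $\nabla v$. Since $M_J^a=M_{J\cup\{j\}}^a$ on $F_j$, the normal components cancel in pairs. Thus $Bv\cdot n=0$ on $\partial T$.

We have $\det DM_{\{j\}}^a=\lambda_j(a)$, and $\det DM_J^a=0$ for $|J|\ge2$. Writing $M_j^a=M^a_{\{j\}}$ and $E_j=E_{\{j\}}$, we get
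$$
\operatorname{div}Bv=(I-K)\operatorname{div}v,\qquad Kp(x)=\sum_j\int\theta(a)\lambda_j(a)\,p(M_j^ax)\,da.
$$
The operator $K$ preserves $P_{k-1}$ and satisfies $K1=1$. It also preserves integrals, because for each $a$ the simplices $M_j^aT$ partition $T$. Expanding the square therefore gives
$$
\mathcal D(p):=\sum_j\int_T\!\int\theta(a)\lambda_j(a)\,|p(M_j^ax)-p(x)|^2\,da\,dx=2\,(p,(I-K)p).
$$

We claim that $\|p\|^2\lesssim\mathcal D(p)$ when $p$ has mean zero. Let $s=\sum_j\lambda_jE_jp$. By Jensen's inequality, $\|E_jp-p\|^2\le\kappa^{-1}\mathcal D(p)$, so $\|s-p\|^2\lesssim\mathcal D(p)$. By (2.3), and because $\int\operatorname{div}_a(\theta m_l)\,da=0$,
$$
\lambda_j\,\partial_lE_jp(x)=-\int\operatorname{div}_a(\theta m_l)\,\big(p(M_j^ax)-p(x)\big)\,da.
$$
Since $\theta=\phi^2$, we have $|\operatorname{div}_a(\theta m_l)|\lesssim\theta^{1/2}$. Hence $\|\lambda_j\nabla E_jp\|^2\lesssim\mathcal D(p)$. The identity
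$$
\nabla s=\sum_j(E_jp-p)\nabla\lambda_j+\sum_j\lambda_j\nabla E_jp
$$
now gives $\|\nabla s\|^2\lesssim\mathcal D(p)$. If $\bar s$ is the mean of $s$, Poincaré's inequality yields
$$
\|p\|\le\|p-\bar s\|\le\|p-s\|+\|s-\bar s\|\lesssim\mathcal D(p)^{1/2}.
$$

Thus $I-K$ is coercive on the mean-zero subspace of $P_{k-1}$, uniformly in $k$, and maps this subspace to itself. Take $v=BR(I-K)^{-1}q$. ∎

### 3.2 The tangential trace

Let $q$ be as in Theorem 3. Suppose that $I\subsetneq N$ and that $v\in P_k^d$ satisfies
$$
\operatorname{div}v=q,\qquad v\cdot n=0\text{ on }\partial T,\qquad v=0\text{ on }F_i\ (i\in I),\qquad\|v\|_1\lesssim\|q\|.\tag{3.1}
$$
Lemma 3.1 provides such a $v$ for $I=\emptyset$. After relabelling, $0\notin I$. We construct a field satisfying (3.1) for $I\cup\{0\}$. After $d+1$ such steps the theorem is proved.

Put $\alpha=1_I$ and $u_l=v\cdot\nabla\lambda_l$. Then $v=\sum_l u_le_l$ and $\sum_l u_l=0$. Also $u_l\in P_k^\alpha$ for all $l$, and $u_l\in P_k^{\alpha+1_l}$ for $l\notin I$.

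*Step 1: use of the condition on $q$.* Let $l\in I$ and write $u_l=\lambda^\alpha p$. Since $\lambda_l$ divides $v$, on $F_l$ we have
$$
q=u_l/\lambda_l=\lambda^{\alpha-1_l}p.
$$
The function $q$ vanishes on $F_0\cap F_l$, while $\lambda^{\alpha-1_l}$ is positive in the relative interior of that face. Hence $p=0$ there.

Lemma 2.2 with $J=\{0,l\}$ gives $u_l=u_l'+u_l''$, where $u_l'\in P_k^{\alpha+1_0}$ and $u_l''\in P_k^{\alpha+1_l}$. By (2.1), both have $H^1$ norm $\lesssim\|q\|$. Set
$$
\tilde v=v-\sum_{l\in I}u_l'\,(e_l-e_0).
$$
Then $\tilde v=v$ on $F_0$, and $\tilde u_l:=\tilde v\cdot\nabla\lambda_l\in P_k^{\alpha+1_l}$ for every $l\in N$.

*Step 2: decomposition along edges.* We claim that
$$
\tilde v=\sum_{l<m}g_{lm}\,(e_l-e_m),\qquad g_{lm}\in P_k^{\alpha+1_l+1_m},\qquad\|g_{lm}\|_1\lesssim\|q\|.\tag{3.2}
$$
We eliminate the components $l=0,\dots,d-1$ in turn. Suppose that $\tilde u_m=0$ for $m<l$. Write $\tilde u_m=\lambda^\alpha\lambda_mp_m$, and let $J=\{l+1,\dots,d\}$. Since $\sum_{m\ge l}\lambda_mp_m=0$, the polynomial $p_l$ vanishes on $T\cap\{\rho_J=0\}$. Also
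$$
|\tilde u_l|/\rho_J\le\sum_{m>l}|\tilde u_m|/\lambda_m .
$$
Lemma 2.2 and (2.1) give $\tilde u_l=\sum_{m>l}g_{lm}$ with $g_{lm}$ as in (3.2).

Subtracting $\sum_{m>l}g_{lm}(e_l-e_m)$ removes the $l$-th component. For $m>l$ it replaces $\tilde u_m$ by $\tilde u_m+g_{lm}$, which still lies in $P_k^{\alpha+1_m}$. After the last step the $d$-th component also vanishes, since the components sum to zero. This proves (3.2).

*Step 3: divergence-free lifting.* The terms of (3.2) with $l=0$ vanish on $F_0$. For $1\le l<m$, put $t=e_l-e_m$ and $s=e_0-e_m$, and define
$$
\psi=\lambda_0\,E_{\{0\}}^{\alpha+1_l+1_m}g_{lm},\qquad w_{lm}=(\partial_s\psi)\,t-(\partial_t\psi)\,s .
$$
Then $w_{lm}\in P_k^d$ is divergence free. Lemma 2.1 gives $\|w_{lm}\|_1\lesssim\|\psi\|_2\lesssim\|g_{lm}\|_1$. The polynomial $\psi$ is divisible by $\lambda^\alpha\lambda_0\lambda_l\lambda_m$, and the traces of $w_{lm}$ are as follows.

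- On $F_0$ we have $\partial_t\psi=0$ and $\partial_s\psi=g_{lm}$. So $w_{lm}=g_{lm}t$ there.
- Let $i\notin\{0,l,m\}$. Then $s$ and $t$ are tangent to $F_i$, so $w_{lm}\cdot n=0$ on $F_i$. If also $i\in I$, then $\psi=0$ on $F_i$, so $w_{lm}=0$ there.
- Let $i\in\{l,m\}$. On $F_i$ the gradient $\nabla\psi$ is parallel to $\nabla\lambda_i$, so $w_{lm}\cdot\nabla\lambda_i=0$. If also $i\in I$, then $\lambda_i^2$ divides $\psi$, so $w_{lm}=0$ on $F_i$.

Therefore $v-\sum_{1\le l<m}w_{lm}$ satisfies (3.1) for $I\cup\{0\}$. This proves Theorem 3. ∎

## 4. The star of an interior vertex

We identify a face $f$ with its set of vertices and write $\lambda^f=\prod_{i\in f}\lambda_i$.

**Lemma 4.1.** Let $f$ be a face of the reference simplex with $\dim f\le d-2$. Let $n\ge d$, and let $q\in P_n$ vanish on all proper faces of $f$. There are polynomials $G_i$, $i\in f$, of degree at most $n$ in the variables $(\lambda_j)_{j\in f}$, such that
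$$
\lambda_i\lambda^f\text{ divides }G_i,\qquad\sum_{i\in f}G_i=q\text{ on }f,\qquad\|G_i\|+\|\rho_{N\setminus f}\nabla G_i\|\lesssim\|q\|.
$$

*Proof.* Suppose that $I\subsetneq f$ and that $u\in P_n^{1_I}$ equals $q$ on $f$, with $\|u\|\lesssim\|q\|$. Initially take $I=\emptyset$ and $u=q$.

Choose $i\in f\setminus I$ and let $J=(N\setminus f)\cup\{i\}$. If $J\ne N$, then $T\cap\{\rho_J=0\}$ is the face $f\setminus\{i\}$. There $u$ vanishes and $\lambda^{1_I}\not\equiv0$. If $J=N$, then $I=\emptyset$. So Lemma 2.2 applies in either case. All pieces except $u_i$ vanish on $f$, and we replace $(u,I)$ by $(u_i,I\cup\{i\})$.

Eventually $I=f$. Since $n>|f|$, we may apply Lemma 2.2 once more, with $J=N$. Again the pieces $u_j$ with $j\notin f$ vanish on $f$. Set $G_i=E_{N\setminus f}^{1_f+1_i}u_i$ for $i\in f$, and use Lemma 2.1. ∎

For a union of elements $D$, let $V(D)$ consist of the fields in $V$ that vanish outside $D$. Let $Q(D)=Q|_D$.

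**Proposition 4.2.** Let $z$ be an interior vertex, $\omega=\omega_z$ and $k\ge2d$. Every $q\in Q(\omega)$ with mean zero equals $\operatorname{div}v$ for some $v\in V(\omega)$ with $\|\nabla v\|\lesssim\|q\|$.

*Proof.* Scale so that $\operatorname{diam}\omega=1$, and let $x_j$ be the position of vertex $j$. For $m=0,\dots,d-2$ in turn, we remove the values of $q$ on the $m$-dimensional faces while keeping $q$ continuous.

Suppose that $q$ vanishes on all faces of dimension less than $m$. Let $f$ be an $m$-face of an element of $\omega$, and apply Lemma 4.1 on that element with $n=k-1$. Regard the $G_i$ as functions on $\omega$ by substituting the hat functions for the variables. They are continuous and vanish on elements not containing $f$. By affine equivalence, the bounds of Lemma 4.1 hold on every element containing $f$, with weight $\rho=1-\sum_{j\in f}\lambda_j$.

If $z\notin f$, let $Z=\{z\}$ and $\nu=1$. If $z\in f$, let $Z$ be the set of all vertices of $\omega$ outside $f$, and let $\nu=d-m$. In both cases, every element of $\omega$ containing $f$ has exactly $\nu$ vertices in $Z$. Put
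$$
\sigma=\sum_{j\in Z}\lambda_j,\qquad r_i=\sum_{j\in Z}\lambda_j\,(x_j-x_i),\qquad v_f=\frac1\nu\sum_{i\in f}G_i\,r_i .
$$
The field $v_f$ is continuous, has degree at most $k$, and contains the factor $\lambda_z$. So $v_f\in V(\omega)$. Since $|r_i|\lesssim\rho$ and $|\nabla r_i|\lesssim1$, we have $\|\nabla v_f\|\lesssim\|q\|$.

On elements containing $f$ we have $\operatorname{div}r_i=\nu$, and $r_i\cdot\nabla\lambda_l=-\sigma\delta_{il}$ for $l\in f$. Hence
$$
\operatorname{div}v_f=\sum_{i\in f}\Big(G_i-\frac\sigma\nu\,\frac{\partial G_i}{\partial\lambda_i}\Big).
$$
The right side is divisible by $\lambda^f$, so this identity holds on all of $\omega$. It shows that $\operatorname{div}v_f$ is continuous on $\omega$, equals $q$ on $f$, and vanishes on every other $m$-face. Subtracting $\sum_f\operatorname{div}v_f$ from $q$ completes the step.

Now $q$ vanishes on all $(d-2)$-faces and still has mean zero. For each interior facet $F$ of $\omega$, the field $(\lambda^F)^2n_F$ lies in $V(\omega)$, because $k\ge2d$. Its flux through $F$ is comparable to $1$, and its divergence vanishes on all $(d-2)$-faces of each element.

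The elements of $\omega$ are connected through interior facets. Using a spanning tree, subtract the divergence of a combination of these fields so that $q$ has mean zero on every element. The coefficients are $O(\|q\|)$. Finally, apply Theorem 3 on each element. ∎

Functions on patches are extended by zero. We write $g\equiv g'$ if $(g-g',q)=0$ for all $q\in Q$, and $L^2_0$ denotes functions with mean zero.

**Corollary 4.3.** Let $z$ be an interior vertex and $k\ge2$. For every $g\in L_0^2(\omega_z)$ there is $w\in V(\omega_z)$ with $\operatorname{div}w\equiv g$ and $\|\nabla w\|\lesssim\|g\|$. Equivalently,
$$
\inf_{c\in\mathbb R}\|q-c\|_{L^2(\omega_z)}\lesssim\sup_{v\in V(\omega_z)}\frac{(\operatorname{div}v,q)}{\|\nabla v\|},\qquad q\in Q.\tag{4.1}
$$

*Proof.* The two statements are equivalent by duality. For $k\ge2d$, apply Proposition 4.2 to the $L^2$ projection of $g$ onto $Q(\omega_z)$.

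For $k<2d$, we use the classical tangential edge bubbles, as in [B, MSW]. Scale to unit diameter, let $t_i=x_i-x_z$, and set
$$
v=-\sum_{i\ne z}\lambda_z\lambda_i\,(\partial_{t_i}q)\,t_i .
$$
Tangential derivatives of $q$ are continuous across facets, so $v\in V(\omega_z)$. The degree is bounded, so equivalence of norms gives $\|\nabla v\|\lesssim\|\nabla q\|_{L^2(\omega_z)}$ and
$$
(\operatorname{div}v,q)=\sum_i\int\lambda_z\lambda_i(\partial_{t_i}q)^2\gtrsim\|\nabla q\|_{L^2(\omega_z)}^2 .
$$
Poincaré's inequality gives (4.1). ∎

## 5. The Fortin operator

### 5.1 Local tools

Every star $\omega_y$, including a boundary star, is star-shaped with respect to a ball of radius comparable to its diameter $h_y$. Indeed, the hyperplanes of the facets opposite $y$ have distance $\gtrsim h_y$ from $y$. The other facets of $\partial\omega_y$ contain $y$ and lie in $\partial\Omega$. By the Lipschitz condition, there is a unit vector $\xi$ with $\xi\cdot n\le-c_\Omega<0$ on all of them. A ball $B(y+ch_y\xi,c'h_y)$ then lies on the inner side of every boundary facet, which proves the claim.

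Fix $y$ and scale so that $h_y=1$. Below, $D$ is $\omega_y$ or a neighbouring star or element. Let $\|g\|_{-1}$ be the $H^{-1}(\mathbb R^d)$ norm of the zero extension of $g$. Define
$$
|||w|||^2=\|\nabla w\|^2+k^2\|w\|^2,\qquad[g]=\|g\|+k\|g\|_{-1}.
$$
Then $[\operatorname{div}w]\lesssim|||w|||$ for $w\in H_0^1(D)^d$. We need three standard tools.

**Bogovskiĭ operator.** By [CM], there is a right inverse $S$ of the divergence on $L_0^2(D)$ that preserves support in $\overline D$. It satisfies $\|Sg\|_{s+1}\lesssim\|g\|_s$ for $s=-1,0,1$, with norms taken on $\mathbb R^d$. The constants are uniform in $D$, because $S$ depends only on the ball.

**Smoothing.** Centre the ball at the origin, call its radius $c$, and let $0<\delta\le\frac12$. Let $f_\delta$ be the mollification of $(1-\delta)^{-d}f(\cdot/(1-\delta))$ at radius $c\delta/2$. Then $f_\delta\in C_c^\infty(\operatorname{int}D)$ and $\int f_\delta=\int f$. Moreover,
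$$
\delta^{-1}\|f-f_\delta\|_{s-1}+\|f_\delta\|_s+\delta\|f_\delta\|_{s+1}\lesssim\|f\|_s\tag{5.1}
$$
for $s=0$, $f\in L^2(D)$, and for $s=1$, $f\in H_0^1(D)$. These are the usual dilation and mollification estimates. The negative-norm estimate follows by duality.

**Jackson approximation.** There are linear maps $\mathcal J_n$ into $P_n$ with
$$
\|\varphi-\mathcal J_n\varphi\|_{H^j(D)}\lesssim(n+1)^{j-s}\|\varphi\|_{H^s(\mathbb R^d)},\qquad0\le j\le s\le2.\tag{5.2}
$$
For example, cut $\varphi$ off inside a larger cube and truncate its Chebyshev series. Writing a test function as $(\varphi-\mathcal J_{k-1}\varphi)+\mathcal J_{k-1}\varphi$ gives, for $g\in L^2(D)$,
$$
\|g\|_{-1}\lesssim k^{-1}\|g\|+\sup_{p\in P_{k-1}}\frac{(g,p)}{\|p\|_{H^1(D)}}.\tag{5.3}
$$

**Lemma 5.1.** There is a linear map $J_y:L^2(\omega_y)^d\to V(\omega_y)$ with $\|J_y\varphi\|\lesssim\|\varphi\|$ and
$$
|||\varphi-J_y\varphi|||\lesssim k^{1-s}\|\varphi\|_s,\qquad\varphi\in H_0^s(\omega_y)^d,\quad s=1,2.
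$$

*Proof.* Let $n_y\lesssim1$ be the number of facets $F\subset\partial\omega_y$, and let $m=\lfloor k/(2n_y)\rfloor$. If $m<2$, then $k\lesssim1$ and we take $J_y=0$. Otherwise define, on $\omega_y$,
$$
\sigma_F=\sum_{i\in F}\lambda_i,\qquad\chi=\prod_{F\subset\partial\omega_y}(1-\sigma_F^m),\qquad J_y\varphi=\chi\,\mathcal J_{\lfloor k/2\rfloor}\varphi .
$$
Then $J_y\varphi\in V(\omega_y)$, and the $L^2$ bound follows from $0\le\chi\le1$.

Let $\tau=\operatorname{dist}(\cdot,\partial\omega_y)$. Since $1-\sigma_F\gtrsim\operatorname{dist}(\cdot,F)\ge\tau$, we have
$$
(1-\chi)+k^{-1}|\nabla\chi|\lesssim e^{-ck\tau}.
$$
Write $\varphi-J_y\varphi=\chi(\varphi-\mathcal J_{\lfloor k/2\rfloor}\varphi)+(1-\chi)\varphi$. The first term is controlled by (5.2). For the second, Hardy's inequality on the uniformly Lipschitz domain $\omega_y$ gives
$$
|||(1-\chi)\varphi|||\lesssim k^{1-s}\big(\|\varphi/\tau^s\|+\|\nabla\varphi/\tau^{s-1}\|\big)\lesssim k^{1-s}\|\varphi\|_s .\qquad∎
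$$

### 5.2 Gaining the factor $1/k$

Let $\tilde\omega_y$ be the union of the stars of the interior vertices belonging to $\omega_y$. By (A), it contains $\omega_y$.

**Lemma 5.2.** For every $g\in L_0^2(\omega_y)$ there is $w\in V(\tilde\omega_y)$ with $\operatorname{div}w\equiv g$ and $|||w|||\lesssim[g]$.

*Proof.* Let $L\ge1$ be a constant to be fixed. First assume $k\ge2L$, and put $\delta=L/k$. We find a discrete field $w'$ and a function $g'\in L_0^2(\omega_y)$ with
$$
g\equiv\operatorname{div}w'+g',\qquad|||w'|||\le C_L[g],\qquad[g']\le CL^{-1}[g],\tag{5.4}
$$
where $C$ is independent of $L$. For $L\ge2C$, iterating (5.4) and summing the geometric series proves the lemma.

*Case 1: $y$ is interior.* Here we obtain $w\in V(\omega_y)$. Corollary 4.3 gives $v\in V(\omega_y)$ with $\operatorname{div}v\equiv g$ and $\|v\|_1\lesssim\|g\|$. Applying (5.3) to $\operatorname{div}v-g$ gives $k\|\operatorname{div}v\|_{-1}\lesssim[g]$.

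The field $u=v_\delta-S\operatorname{div}v_\delta\in H_0^2(\omega_y)^d$ is divergence free. By (5.1) and the bounds on $S$,
$$
\|u\|_1+\delta\|u\|_2\lesssim\|g\|,\qquad\|v-u\|\lesssim\|v-v_\delta\|+\|\operatorname{div}v\|_{-1}\lesssim\delta\,[g].
$$
Thus $|||v-u|||\lesssim L[g]$. Lemma 5.1 gives $|||u-J_yu|||\lesssim L^{-1}\|g\|$. So (5.4) holds with
$$
w'=v-J_yu,\qquad g'=\operatorname{div}(J_yu-u).
$$

*Case 2: $y$ is on the boundary.* For each element $T\subset\omega_y$, smooth $g\mathbf 1_T$ inside $T$, and set
$$
g_T=g\mathbf 1_T-(g\mathbf 1_T)_\delta,\qquad g^\sharp=\sum_T(g\mathbf 1_T)_\delta .
$$
By (5.1), $g_T\in L_0^2(T)$ and $[g_T]\lesssim L\|g\|$. Apply Case 1 on the star of an interior vertex of $T$. This gives $w_T\in V(\tilde\omega_y)$ with $\operatorname{div}w_T\equiv g_T$ and $|||w_T|||\le C_L\|g\|$.

The function $g^\sharp=g-\sum_Tg_T$ is smooth, compactly supported and of mean zero. It satisfies $[g^\sharp]\lesssim L[g]$ and $\|g^\sharp\|_1\lesssim\delta^{-1}\|g\|$. So $u=Sg^\sharp\in H_0^2(\omega_y)^d$ satisfies $|||u|||\lesssim L[g]$ and $|||u-J_yu|||\lesssim L^{-1}\|g\|$. Then (5.4) holds with
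$$
w'=J_yu+\sum_Tw_T,\qquad g'=\operatorname{div}(u-J_yu).
$$

*Bounded degrees.* With $L$ now fixed, let $k<2L$. For $q\in Q$, we use Poincaré's inequality, an inverse estimate, (A) and (4.1) to get
$$
(g,q)\lesssim\|g\|\,\|\nabla q\|_{L^2(\omega_y)}\lesssim\|g\|\sup_{v\in V(\tilde\omega_y)}\frac{(\operatorname{div}v,q)}{|||v|||}.
$$
Duality gives the required $w$. ∎

For $e\in L^2(\omega_y)^d$, let $C_ye$ be the field of least $|||\cdot|||$ norm in $V(\tilde\omega_y)$ satisfying $(C_ye,\nabla q)=(e,\nabla q)$ for all $q\in Q$.

**Lemma 5.3.** The map $C_y$ is well defined and linear, and $\|C_ye\|\lesssim k\|e\|$. If $e\in H_0^1(\omega_y)^d$, then $|||C_ye|||\lesssim|||e|||$.

*Proof.* Define $g\in Q(\omega_y)$ by $(g,q)=-(e,\nabla q)$ for all $q\in Q(\omega_y)$. It has mean zero. The Markov inverse inequality $\|\nabla q\|\lesssim k^2\|q\|$ on simplices gives $\|g\|\lesssim k^2\|e\|$. Then (5.3) gives $[g]\lesssim k^2\|e\|$.

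By Lemma 5.2 the constraints can be met, and $k\|C_ye\|\le|||C_ye|||\lesssim k^2\|e\|$. Least-norm solutions in a Hilbert space depend linearly on the data. For $e\in H_0^1(\omega_y)^d$, apply Lemma 5.2 to $g=\operatorname{div}e$ instead. ∎

### 5.3 Proof of Theorem 1

Return to the original scale. Let $I_1$ be the piecewise linear Clément operator with zero boundary values, and let $\omega_T$ be the union of the elements touching $T$. Then $\|I_1v\|_{L^2(T)}\lesssim\|v\|_{L^2(\omega_T)}$. For $v\in H_0^1(\Omega)^d$ we also have
$$
h_T^{-1}\|v-I_1v\|_{L^2(T)}+\|\nabla(v-I_1v)\|_{L^2(T)}\lesssim\|\nabla v\|_{L^2(\omega_T)}.
$$
For every vertex $y$, put $v_y=\lambda_y(v-I_1v)$ and $e_y=v_y-J_yv_y$. Define
$$
\Pi v=I_1v+\sum_y\big(J_yv_y+C_ye_y\big).
$$
Then
$$
v-\Pi v=\sum_y(e_y-C_ye_y),
$$
and each summand is orthogonal to $\nabla Q$. The $L^2$ bound follows from Lemmas 5.1 and 5.3.

If $v\in H_0^1(\Omega)^d$, then $v_y\in H_0^1(\omega_y)^d$. The same two lemmas give
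$$
\|\nabla(e_y-C_ye_y)\|+\frac k{h_y}\|e_y-C_ye_y\|\lesssim\|\nabla v_y\|.
$$
By the Clément estimate, the right side is bounded by a constant times the norm of $\nabla v$ on the elements touching $\omega_y$. Only the boundedly many vertices $y\in\omega_T$ contribute on $T$, and for them these elements lie in $U_T$. ∎

### 5.4 Proof of Theorem 2

Let $v\in H_0^1(\Omega)^d$. Summing the estimates of Theorem 1 gives
$$
\|\nabla\Pi v\|\lesssim\|\nabla v\|,\qquad\|\Pi v\|\lesssim\min\Big\{k\|v\|,\ \|v\|+\frac hk\|\nabla v\|\Big\}.
$$
Hence $\|\Pi v\|_{V,\varepsilon}\lesssim\min\{k,1+h/(k\varepsilon)\}\,\|v\|_{V,\varepsilon}$. Since $(\operatorname{div}\Pi v,q)=(\operatorname{div}v,q)$ for $q\in Q$, the bound on $\beta_k(\varepsilon)$ follows from (1.1).

The preconditioner is the Riesz map for $\|\cdot\|_{V,\varepsilon}$ and the discrete pressure norm, in which the infimum defining $\|q\|_{Q,\varepsilon}$ is restricted to $r\in Q$. We check that the two pressure norms are uniformly equivalent when $\varepsilon\ge h/k$.

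Let $r\in H^1(\Omega)$. On each star, subtract the mean of $r$, extend to $\mathbb R^d$, and apply (5.2). This gives $p_y\in P_{k-2}$ with
$$
\|\nabla(r-p_y)\|_{L^2(\omega_y)}+\frac k{h_y}\|r-p_y\|_{L^2(\omega_y)}\lesssim\|\nabla r\|_{L^2(\omega_y)}.
$$
Then $r_h=\sum_y\lambda_yp_y\in Q$ satisfies $\|\nabla r_h\|+\varepsilon^{-1}\|r-r_h\|\lesssim\|\nabla r\|$, which proves the equivalence.

The velocity form is the inner product of $\|\cdot\|_{V,\varepsilon}$. Also,
$$
|(\operatorname{div}v,q)|\le\|v\|_{V,\varepsilon}\|q\|_{Q,\varepsilon},\qquad v\in H_0^1(\Omega)^d.\tag{5.5}
$$
All of Brezzi's conditions therefore hold uniformly for $\varepsilon\ge h/k$. This bounds the preconditioned operator and its inverse, as in [MSW, Section 2]. ∎

## 6. Proof of Theorem 4

In this section constants may depend on the fixed mesh. We use standard facts about Jacobi polynomials [Sz].

Let $j_n(t)=P_n^{(d,0)}(2t-1)$. It is orthogonal to $P_{n-1}$ on $(0,1)$ with weight $(1-t)^d$, and
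$$
j_n(0)=(-1)^n,\qquad j_n(1)=\binom{n+d}d,\qquad\int_0^1j_n^2\,(1-t)^{d-1}dt=\frac1d .
$$
Orthogonality implies
$$
\int_0^1j_n\,W\,(1-t)^{d-1}dt=0\qquad\text{if }W\in P_n\text{ and }W(1)=0.\tag{6.1}
$$
We also have
$$
(n+d)j_n-nj_{n-1}=(2n+d)P_n^{(d-1,0)}(2t-1).
$$
The right side has norm $(2n+d)^{1/2}$ in $L^2((1-t)^{d-1}dt)$. Using this identity twice, we find a constant $c_k$ such that $j_{k-2}-c_kj_k$ has norm $O(k^{-1/2})$ in that space.

Finally, let $T$ be a simplex with vertex $z$, and let $u\in P_n(T)$. For any continuous function $F$,
$$
\int_TF(\lambda_z)\,u\,dx=d\,|T|\int_0^1F(t)\,W(t)\,(1-t)^{d-1}dt.\tag{6.2}
$$
Here $W(t)$ is the mean of $u$ on $\{\lambda_z=t\}$, so $W\in P_n$ and $W(1)=u(z)$.

**(a)** Let $z$ be an interior vertex. Let $q=p(\lambda_z)\in Q$, where $p'=j_{k-2}$. Then $\|\nabla q\|\simeq1$.

For $v\in V$, apply (6.2) to $u=v\cdot\nabla\lambda_z$ and sum over $T\subset\omega_z$. The resulting polynomial $\sum_T|T|W_T$ takes the value $v(z)\cdot\int\nabla\lambda_z=0$ at $t=1$. By (6.1),
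$$
|(v,\nabla q)|=\Big|\int(j_{k-2}-c_kj_k)(\lambda_z)\;v\cdot\nabla\lambda_z\Big|\lesssim k^{-1/2}\|v\|.\tag{6.3}
$$
Taking $v=\Pi\nabla q$ gives $\|\nabla q\|^2\lesssim k^{-1/2}\|\Pi\nabla q\|$, which proves (a).

**(b)** Keep the same $q$. Fix a small $\eta>0$ and put $s=1-\lambda_z$. Choose a nonzero function $\chi\ge0$ in $C_c^\infty(1,4)$, and define
$$
\varphi=\chi(s/\eta^2)\,p'(\lambda_z)\,\frac{z-x}{s}\in H_0^1(\omega_z)^d.
$$
Since $(z-x)\cdot\nabla\lambda_z=s$ on $\omega_z$, we have $(\varphi,\nabla q)=\int\chi(s/\eta^2)\,p'(\lambda_z)^2$.

Darboux's formula [Sz, Theorem 8.21.8] states that, uniformly for $\vartheta$ in compact subsets of $(0,\pi)$,
$$
P_n^{(a,b)}(\cos\vartheta)=\frac{\cos\big((n+\frac{a+b+1}2)\vartheta-\frac{(2a+1)\pi}4\big)}{\sqrt{\pi n}\,(\sin\frac\vartheta2)^{a+1/2}(\cos\frac\vartheta2)^{b+1/2}}+O(n^{-3/2}).
$$
Apply it with $s=\sin^2(\vartheta/2)$ to $p'$ and to $p''=(k+d-1)P_{k-3}^{(d+1,1)}(2t-1)$. For $k\ge k(\eta)$, on the region $\eta^2\le s\le4\eta^2$,
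$$
|p'|\lesssim k^{-1/2}\eta^{-d-1/2},\qquad|p''|\lesssim k^{1/2}\eta^{-d-3/2}.
$$
This region has measure comparable to $\eta^{2d}$, and the squared cosine converges weakly to $1/2$ as $k\to\infty$. Hence, for $k\ge k(\eta)$ and with constants independent of $\eta$,
$$
(\varphi,\nabla q)\gtrsim(k\eta)^{-1},\qquad\|\varphi\|+\frac\eta k\|\nabla\varphi\|\lesssim(k\eta)^{-1/2}.
$$
For large $k$ we have $\varepsilon_k\le\eta/k$, so (5.5) gives $\|q\|_{Q,\varepsilon_k}\gtrsim(k\eta)^{-1/2}$. Together with (6.3), this yields $\limsup_k\beta_k(\varepsilon_k)\lesssim\eta^{1/2}$. Let $\eta\to0$.

**(c)** Suppose that the vertex $y$ belongs only to $T$. Put $\sigma=\sum_{i\in T}\lambda_i$ and
$$
q=j_{k-1}(\lambda_y)-j_{k-1}(0)\,(1-\sigma^{k-1})\in Q.
$$
Outside $T$ we have $q=\pm\sigma^{k-1}$, whose $L^2$ norm there is $O(k^{-1/2})$. On $T$ we have $q=j_{k-1}(\lambda_y)$, so $\|q\|_{L^2(T)}^2=|T|$. By (6.1) with $W=j_{k-1}-j_{k-1}(1)$, the mean of $q$ on $T$ is $1/j_{k-1}(1)$, which tends to zero. Thus $\inf_c\|q-c\|\gtrsim1$.

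Every $v\in V$ vanishes on all facets of $T$ through $y$, so $\operatorname{div}v(y)=0$. By (6.1) and (6.2), $(\operatorname{div}v,q)_T=0$. Therefore $|(\operatorname{div}v,q)|\lesssim k^{-1/2}\|\nabla v\|$, which proves (c). ∎
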